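\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Dif}{\mathrm{Dif}}
\newcommand{\Poiss}{\mathrm{Poiss}}
\newcommand{\Ex}{\mathbf E\,}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{propos}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{fprobl}{First Problem}
\newtheorem*{sprobl}{Second Problem}
\newtheorem*{klemma}{Key Lemma}

\theoremstyle{remark}
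\newtheorem*{remark}{Remark}

\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\title[Growth of Hamiltonian cohomology]
{The growth of the cohomology of Hamiltonian vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\section*{Introduction}

Let $W_d$ be the Lie algebra of polynomial vector fields on $\C^d$,
$d\ge2$. Let $S_d$ be the subalgebra of divergence-free fields and, for
even $d$, let $\Ham_d$ be the subalgebra of fields preserving
$dx_1\wedge dx_2+dx_3\wedge dx_4+\cdots$. If $\g$ is one of these three
algebras, $\g_m$ denotes the space of fields with homogeneous
coefficients of degree~$m$. Such a field has \emph{weight} $m-1$, and the
chain complex is graded by weight. We put
$$
b_q(\g)=\dim H_q(\g;\C).
$$
This is also the dimension of the continuous (Gelfand--Fuks) cohomology
of the algebra $\widehat\g=\prod\g_m$ of formal vector fields.

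In \cite{Sh2} Shoikhet constructed cocycles of degrees $2n+1,2n+3,\dots$
on the Lie algebra $\Dif_n$ of polynomial differential operators. He
tested the first of them for nontriviality by its Hamiltonian limit, and
observed that the limits of the others are hard to handle. These limits
lie in the cohomology of the Poisson algebra $\Poiss_{2n}$, a central
extension of $\Ham_{2n}$. On the quantum side, after passing to infinite
matrices, the lifting cocycles freely generate the whole cohomology
(\cite{FT}, \cite{Sh3}). On the Hamiltonian side no description is
available, and the basic question is how large the cohomology is.

The cohomology of $W_d$ is finite-dimensional \cite{F}. For $\Ham_2$,
Gelfand, Kalinin and Fuks \cite{GKF} found an unexpected class of
degree~$7$ and weight~$8$, and Perchik \cite{P} detected many more by
computing Euler characteristics. See \cite{KM} and \cite{MF} for later
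computations and conjectures. For fields on the line vanishing to a given
order, Goncharova \cite{G} showed that $b_q$ is a polynomial in $q$ for
$q\ge1$. Feigin, Kanel-Belov and Khoroshkin \cite{FKK} proved Gelfand's
conjecture that $b_q$ is finite for subalgebras of finite codimension
in~$W_d$. Their theorem rests on Noetherianity and states no bound in
terms of $q$. The algebras $S_d$ and $\Ham_d$ have infinite codimension.

We determine the type of growth of $b_q$. There are two things to do.

\begin{fprobl}
Bound the Betti numbers of $\Ham_d$ and $S_d$ from below.
\end{fprobl}

\begin{sprobl}
Bound them from above, in all weights at once, by a function of the same
type.
\end{sprobl}

Our main result is Theorem~2.1, which solves the Second Problem:
\emph{for $W_d$, $S_d$, $\Ham_d$, and for every open subalgebra of their
completions,}
\begin{equation}\label{main}
b_q\le C^q\qquad(q\ge1).
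\end{equation}
The First Problem is much easier. We treat it in Section~1, by applying
Laplace's method to Perchik's formula, in order to show that
\eqref{main} is sharp. Together the two bounds give, for $\g=\Ham_d$ or
$S_d$ and all large~$q$,
\begin{equation}\label{both}
e^{cq}\le b_0(\g)+b_1(\g)+\dots+b_q(\g)\le e^{Cq},\qquad 0<c<C .
\end{equation}
So the Poincar\'e series has radius of convergence strictly between $0$
and~$1$. It also follows that almost all classes of weight at most $w$
have degree of order $w^{d/(d+1)}$, and that \eqref{main} holds for
$\Poiss_{2n}$ and $\Dif_n$ (Corollary~2.7).

The space of $q$-chains is infinite-dimensional, so \eqref{main} cannot
come from counting chains. We choose a Bergman--Sobolev norm on the unit
ball and regard a harmonic $q$-chain as a state of $q$ fermions in the
ball. The Cartan homotopy formula forbids the degree carried by these
particles to concentrate near a boundary point, at any scale. This is the
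Key Lemma~2.3. It implies that, in the hyperbolic geometry of the ball,
the particles span a tree of expected size $O(q)$, and there are only
exponentially many such trees. Section~2 deduces the Theorem from the Key
Lemma, and Section~3 proves the Key Lemma.

Harmonic chains go back to Kostant. They were used for vector fields on
the line in \cite{GFF} and for current algebras in \cite{FGT}. Those
papers rely on exact formulas for the Laplacian, which we replace by
estimates. The coherent states and molecules used below are standard
tools (\cite{B}, \cite{CR}). The use of a complex saddle point in
Section~1 is familiar from the study of superconformal indices
\cite{CKKN}.

We do not find the exact rate of growth, and our lower bound concerns the
sum in \eqref{both} rather than each term. We do not treat contact vector
fields, or the nontriviality of the individual lifting cocycles
on~$\Dif_n$.

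Throughout, $G$ is the compact symplectic group if $\g=\Ham_d$, and
$G=SU(d)$ otherwise. It acts on $\g$, and it is transitive on the unit
sphere of~$\C^d$. The letters $c,C$ denote positive constants which may
change from line to line. They never depend on~$q$.

\section{The lower bound}

\subsection{}
In this Section $\g$ is $\Ham_d$ or $S_d$, so that
$\g_1=\Lie G\otimes\C$. Let $C_{q,w}$ be the part of weight $w$ of the
space $(\Lambda^q(\g/\g_1))^G$ of relative chains. Write
$$
\sum_{m\ge2}t^{m-1}\tr(g|\g_m)=\frac{A(t,g)}{\det(1-tg^{-1})}.
$$
With $V=\C^d$, the module $\g_m$ is $S^{m+1}V^*$ for $\Ham_d$ and
$S^mV^*\otimes V-S^{m-1}V^*$ for $S_d$. Hence $A$ is a polynomial in $t$
and in the entries of $g^{\pm1}$, it is divisible by~$t$, and $a=A(1,1)$
equals $1$ or $d-1$ respectively. As in \cite{P}, for $0<|t|<1$ the series
$\chi(t)=\sum(-1)^qt^w\dim C_{q,w}$ is given by
\begin{equation}\label{perchik}
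\chi(t)=\int_G\det(1-t^{-1}g)\,
\exp\Bigl(-\sum_{l\ge1}\frac{A(t^l,g^l)}{l\det(1-t^lg^{-l})}\Bigr)dg .
\end{equation}

\begin{lemma}
Let $\alpha=1+i\tan\frac\pi{d+1}$ and $\mu=\cos^{d+1}\frac\pi{d+1}$. Then
$$
\lim_{\eps\to+0}\eps^d\log|\chi(e^{-\eps\alpha})|=a\,\zeta(d+1)\,\mu>0 .
$$
\end{lemma}

\begin{proof}
First we show that for $Y\in\Lie G$
\begin{equation}\label{cos}
-\re\det(\alpha+Y)^{-1}\le\mu,\quad\text{with equality only at }Y=0.
\end{equation}
Write the eigenvalues of $\alpha+Y$ as $1+i\tan\phi_j$, $|\phi_j|<\pi/2$.
The left side is $\prod_{j=0}^d\cos\phi_j$, where $\phi_0$ is chosen so
that $\phi_0+\dots+\phi_d$ is an odd multiple of~$\pi$. If the product is
positive we may take $|\phi_0|<\pi/2$. By strict concavity of $\log\cos$
it is then at most $\mu$, with equality only if all $\phi_j$ equal
$\frac\pi{d+1}$ or all equal $-\frac\pi{d+1}$. The second case is
excluded by $\tr Y=0$.

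Put $t=e^{-\eps\alpha}$ and write the exponential in \eqref{perchik} as
$\exp(\eps^{-d}F_\eps(g))$. The $l$-th term of $F_\eps$ is at most
$$
C\eps^dl^{-1}e^{-l\eps/2}(1-e^{-l\eps/2})^{-d}\le Cl^{-d-1}
$$
in absolute value. This holds for all $g\in G$, and also for
$g=e^{\eps Y}$ with $Y$ in a small complex neighbourhood of~$0$. On that
neighbourhood, therefore, we have uniform convergence
$$
F_\eps(e^{\eps Y})\to F(Y)=-a\,\zeta(d+1)\det(\alpha+Y)^{-1}.
$$

Let $U\subset\Lie G$ be a small ball about $0$. Take any sequences
$\eps\to0$ and $g\in G\setminus\exp(\eps U)$. Pass to a subsequence such
that for each $l$ either $\|g^l-1\|/\eps\to\infty$, or
$g^l=\exp(l\eps Y_l)$ with $Y_l$ convergent. In the first case the $l$-th
term tends to~$0$. In the second its real part has limit at most
$a\mu l^{-d-1}$ by \eqref{cos}, and strictly less if $l=1$. So there is
$\delta>0$ such that $\re F_\eps\le\re F(0)-\delta$ outside
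$\exp(\eps U)$ for small~$\eps$.

Since $F_\eps$ is a class function and $G$ is simple, on $U$ we have
$F_\eps(e^{\eps Y})=F_\eps(1)-c_\eps|Y|^2+O(|Y|^3)$, where
$|Y|^2=-\tr Y^2$. Here $c_\eps\to-\frac12a\zeta(d+1)\alpha^{-d-2}$. This
number has argument $-\frac\pi{d+1}$, hence positive real part.
Substitute $Y=\eps^{d/2}Y'$. The integral over $\exp(\eps U)$ becomes
$\exp(\eps^{-d}F_\eps(1))$, times a power of $\eps$, times a quantity
which tends to a nonzero Gaussian integral.
\end{proof}

\subsection{}
\begin{theorem}
For all large $q$, the homology of $\g$ in degrees at most $q$ and
weights at most $Cq^{1+1/d}$ has dimension at least $e^{cq}$.
\end{theorem}

\begin{proof}
Since $\dim\g_m=O(m^{d-1})$, we have
$$
\sum_{j,w}2^je^{-\eps w/2}\dim C_{j,w}\le
\prod_m\bigl(1+2e^{-\eps(m-1)/2}\bigr)^{\dim\g_m}\le e^{C\eps^{-d}}.
$$
Write $\chi(e^{-\eps\alpha})$ in terms of the relative homology. For
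large $C'$ the terms with $j>C'\eps^{-d}$ or $w>C'\eps^{-d-1}$ contribute
$O(1)$. Since $w\ge-d$, Lemma~1.1 with $C'\eps^{-d}=q$ gives the
statement for the relative homology. By H.~Cartan's theorem
\cite[Ch.~5]{GS}, the relative cochain complex is quasi-isomorphic to
$(S\g_1^*\otimes C^*(\widehat\g))^G$, weight by weight. So the relative
cohomology is the limit of a spectral sequence starting from
$(S\g_1^*)^G\otimes H^*(\widehat\g)$. The first factor has polynomial
growth, and the Theorem follows.
\end{proof}

\section{The upper bound}

\subsection{}
\begin{theorem}
Let $\g$ be $W_d$, $S_d$ or $\Ham_d$, let $\h\subset\widehat\g$ be an
open subalgebra, and let $V$ be a finite-dimensional continuous
$\h$-module. There is a constant $C$ such that the continuous cohomology
satisfies $\dim H^q(\h;V)\le C^q$ for all $q\ge1$.
\end{theorem}

Put $\n=\bigoplus_{m\ge m_0}\g_m$. For a suitable $m_0\ge2$ the
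completion $\widehat\n$ lies in $\h$ and annihilates~$V$. It acts
nilpotently on the finite-dimensional space $\h/\widehat\n$. The
Hochschild--Serre spectral sequence of this subalgebra gives
\begin{equation}\label{HS}
\dim H^q(\h;V)\le\dim V\cdot\sum_j\dim\Lambda^j(\h/\widehat\n)\cdot
b_{q-j}(\n).
\end{equation}
So it suffices to prove that $b_q(\n)\le C^q$. From now on $\n$ is fixed,
and constants may depend on it.

\subsection{}
Let $\B\subset\C^d$ be the open unit ball, $\Sigma$ its boundary, and
$\la x,y\ra=\sum x_i\bar y_i$. Put
$$
h_a=1-|a|^2,\qquad D(a,b)=|1-\la a,b\ra|,\qquad da=h_a^{-d-1}dV(a),
$$
where $dV$ is Lebesgue measure. On the closed ball $\sqrt D$ satisfies
the triangle inequality. For $y\in\Sigma$ and $r\le2$, the set
$\{y'\in\Sigma:D(y,y')<r\}$ has area comparable to $r^d$. For both facts
see \cite[5.1.2, 5.1.4]{R}. Also $D(a,b)\ge h_a/2$ and
$|a-b|^2\le2D(a,b)$.

We fix the numbers
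$$
\eta=\tfrac18,\qquad\gamma=\tfrac1{32},\qquad p=32(d+1),\qquad
\kappa=k+\beta+\gamma,\qquad\nu=2\kappa-d-1 .
$$
Here $\beta=0$ for $W_d$ and $\beta=\frac12$ for $S_d$ and $\Ham_d$. The
integer $k$ is large and depends only on $d$; see Subsection~3.1.

Let $E$ be the operator of multiplication by $m$ on $\g_m$. For $X\in\n$
put
$$
JX(a)=h_a^\kappa\,(E^kX)(a)\in\C^d,\qquad
\|X\|^2=\int_\B|JX|^2da=\int_\B|E^kX|^2h^\nu dV .
$$
The spaces $\g_m$ are mutually orthogonal, and $G$ acts unitarily. Let
$\cH$ be the completion of~$\n$. For a standard basis vector $v$ of
$\C^d$ define $\varphi_{a,v}\in\cH$ by
$\la X,\varphi_{a,v}\ra=\la JX(a),v\ra$. We omit $v$ from the notation:
in integrals and densities involving $\varphi_a$, a sum over $v$ is
understood. Thus $X=\int JX(a)\varphi_a\,da$. The Bergman kernel for the
weight $h^\nu$ is $c(1-\la x,a\ra)^{-2\kappa}$ \cite[7.1]{R}, so
$\|\varphi_a\|\le C$.

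A chain $\omega\in\Lambda^q\n$ is \emph{harmonic} if it is a cycle and is
orthogonal to all boundaries. The chain complex is an orthogonal sum of
finite-dimensional complexes, so the space of harmonic $q$-chains has
dimension $b_q(\n)$. If $\|\omega\|=1$, then
\begin{equation}\label{prob}
\frac1{q!}\,|\la\omega,\varphi_{a_1}\wedge\dots\wedge\varphi_{a_q}\ra|^2
\,da_1\cdots da_q
\end{equation}
is a probability measure on $\B^q$. We denote its expectation by
$\mathbf E$, call the points $a_i$ \emph{particles}, and write
$h_i=h_{a_i}$. A particle at $a$ should be pictured as a vector field of
degree about $1/h_a$, concentrated near $a/|a|$.

\subsection{}
The \emph{scale} $r$ always runs through $1,\frac12,\frac14,\dots$. For
$y\in\Sigma$ put
$$
u_{r,y}(a)=\Bigl|1+\frac{1-\la a,y\ra}r\Bigr|^{-p}.
$$
This function is comparable to $(1+D(a,y)/r)^{-p}$. Let $d_ry$ be
$r^{-d}$ times the area measure on~$\Sigma$. Since $p\gamma=d+1$, we have
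\begin{equation}\label{sphere}
\int_\Sigma u_{r,y}(a)^\vartheta\,d_ry\le C\min(1,r/h_a)
\qquad(\vartheta\ge\gamma).
\end{equation}

\begin{defin}
For a configuration $(a_1,\dots,a_q)$ write $u_i=u_{r,y}(a_i)$ and put
\begin{align*}
M&=M_{r,y}=\sum_iu_i\frac r{h_i},\\
R_{r,y}&=(1+M)^{\eta-1}\sum_iu_i\Bigl(1+\frac r{h_i}\Bigr)^{1/2}
+(1+M)^{-1}\sum_iu_i\frac r{h_i}\Bigl(1+\frac r{h_i}\Bigr)^\gamma .
\end{align*}
\end{defin}

Thus $M_{r,y}$ measures the total degree carried by the particles within
distance $r$ of $y$, in units of $1/r$. The quantity $R_{r,y}$ is an error
term. If $L$ is a power of $2$, then
$$
M'=L\,M_{r/L,y}\le M
$$
is the part of $M$ which lies within distance $r/L$ of~$y$. The next
statement says that, for a harmonic chain, this part is on average a
small fraction of~$M$.

\begin{klemma}
For every harmonic chain of norm $1$ and all $r,y,L$,
$$
\Ex M'^2(1+M)^{\eta-2}\le CL^{-1/4}\,\Ex M'(1+M)^{\eta-1}+C_L\Ex R_{r,y}.
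$$
The constants do not depend on $q$, $\omega$, $r$, $y$, and $C$ does not
depend on~$L$.
\end{klemma}

The proof is given in Section~3.

\subsection{}
We sum over all scales and positions. Put $\Psi(M)=M(1+M)^{\eta-1}$ and
\begin{gather*}
\Phi=\sum_r\int_\Sigma\Psi(M_{r,y})\,d_ry,\qquad
\cR=\sum_r\int_\Sigma R_{r,y}\,d_ry,\\
I=\sum_r\int_\Sigma M'(1+M)^{\eta-1}d_{r/L}y .
\end{gather*}
For each $r$ fix a maximal set $\Sigma_r\subset\Sigma$ whose distinct
points satisfy $D\ge r$. The sets $\{y:D(y,y_0)<r/4\}$,
$y_0\in\Sigma_r$, are disjoint and have $d_r$-measure at least~$c$. We
call them \emph{caps}.

\begin{lemma}
For every configuration:

\emph{(i)} $\cR\le\eps\Phi+C_\eps q$ for any $\eps>0$;

\emph{(ii)} $\Phi\le CI+C_Lq$, where $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
By \eqref{sphere}, for $T\ge1$ we have
\begin{equation}\label{light}
\sum_i\ \sum_{r\le Th_i}\int u_{r,y}(a_i)\,d_ry\le C_Tq .
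\end{equation}

(i) By \eqref{light}, the terms of $\cR$ with $r/h_i\le T$ contribute at
most $C_Tq$. The other terms in the first summand of $R_{r,y}$ add up to
at most $CT^{-1/2}\Psi(M)$.

For the second summand, group the particles with $r/h_i>T$ according to
the point $y_0\in\Sigma_r$ nearest to $a_i/|a_i|$. Consider a nonempty
group, and let $\mu>T$ be the sum of its numbers $r/h_i$. Within the
group $u_i$ is comparable to $u_{r,y}(y_0)$. So the group contributes to
$R_{r,y}$ at most
$$
C\mu^\gamma\min\bigl(1,\mu\,u_{r,y}(y_0)\bigr)\le
C\mu^{2\gamma}u_{r,y}(y_0)^\gamma .
$$
The integral of this is at most
$C\mu^{2\gamma}\le CT^{-1/16}\mu^\eta$. On the cap about $y_0$ we have
$M_{r,y}\ge c\mu$, so the sum of $\mu^\eta$ over all groups and scales is
at most $C\Phi$. Now take $T$ large.

(ii) Expand the first factor $M$ in $\Psi(M)$ as a sum over particles. By
\eqref{light}, the terms with $r/h_i\le L$ contribute at most $C_Lq$. Let
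$r/h_i>L$, and let $y'\in\Sigma$ satisfy $D(y',a_i/|a_i|)<r/L$. The
triangle inequality gives $u_{r,y}(y')\,u_{r,y'}\le Cu_{r,y}$, and
$u_{r,y}(y')$ is comparable to $u_{r,y}(a_i)$. Hence
$1+M_{r,y}\ge c\,u_{r,y}(a_i)(1+M_{r,y'})$. By \eqref{sphere} with
$\vartheta=\eta$,
$$
\int u_{r,y}(a_i)(1+M_{r,y})^{\eta-1}d_ry\le C(1+M_{r,y'})^{\eta-1}.
$$
These points $y'$ form a set of $d_{r/L}$-measure at least $c$, on which
$u_{r/L,y'}(a_i)\ge c$. Averaging over them and multiplying by $r/h_i$,
we bound the $(i,r)$ term of $\Phi$ by $C$ times the $(i,r)$ term of~$I$.
\end{proof}

\subsection{}
\begin{propos}
Every harmonic $q$-chain of norm $1$ satisfies $\Ex\Phi\le Cq$.
\end{propos}

\begin{proof}
Both $\Phi$ and $I$ are at most $C_L\sum h_i^{-1}$. The measure
\eqref{prob} is a polynomial times $\prod h_i^\nu\,dV(a_i)$, so their
expectations are finite. We claim that
$$
M'(1+M)^{\eta-1}\le L^{1/5}M'^2(1+M)^{\eta-2}
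+2L^{-1/20}\Psi(M_{r/L,y})+2LR_{r/L,y}.
$$
If $1+M\le L^{1/5}M'$, the first term suffices. If $M_{r/L,y}\le1$, the
third suffices, because always $R\ge M/(1+M)$. In the remaining case the
left side is at most
$L^{(\eta-1)/5}M'^\eta=L^{-1/20}M_{r/L,y}^\eta$, and the second term
suffices.

Integrate against $d_{r/L}y$, sum over $r$, and apply the Key Lemma:
$$
\Ex I\le CL^{-1/20}(\Ex I+\Ex\Phi)+C_L\Ex\cR .
$$
Fix $L$ large. Lemma~2.4(ii) then gives $\Ex\Phi\le C_L(\Ex\cR+q)$. Now
apply Lemma~2.4(i) with $\eps$ small.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem 2.1]
Form a tree whose vertices are a root and the pairs $(r,y)$ with
$y\in\Sigma_r$. The parent of $(r,y)$ is $(2r,y')$, where $y'$ is a
nearest point of $\Sigma_{2r}$; the parent of $(1,y)$ is the root. The
valences are bounded. Assign a point $a\ne0$ to the vertex $(r,y)$ such
that $r/2<h_a\le r$ and $y$ is a point of $\Sigma_r$ nearest to $a/|a|$.
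The points assigned to one vertex form a set of $da$-measure at most~$C$.

A configuration spans a subtree, consisting of the vertices of its
particles and all their ancestors. If $(r,y)$ belongs to this subtree,
then some particle has $h_i\le r$ and $D(a_i,y)\le Cr$, as one sees by
summing a geometric series for $\sqrt D$. So $M_{r,y'}\ge c$ for $y'$ in
the cap about~$y$. Hence the subtree has at most $1+C\Phi$ vertices.

Let $Z=\{\Phi\le2C_0q\}\subset\B^q$, where $C_0$ is the constant of
Proposition~2.5. A tree of bounded valence has at most $C^j$ rooted
subtrees with at most $j$ vertices, since each is traced by a walk of
length at most $2j$. Therefore
$$
\int_Zda_1\cdots da_q\le C^q(Cq)^q .
$$
By Markov's inequality, for every harmonic chain of norm $1$ the measure
\eqref{prob} of $Z$ is at least~$\frac12$. Sum this over an orthonormal
system of harmonic chains. Bessel's and Hadamard's inequalities give
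$$
\frac12\,b_q(\n)\le\frac1{q!}\int_Z
\|\varphi_{a_1}\wedge\dots\wedge\varphi_{a_q}\|^2da_1\cdots da_q
\le\frac{C^qq^q}{q!}\le(eC)^q .
$$
Together with \eqref{HS} this proves the Theorem.
\end{proof}

\subsection{}
\begin{corollary}
\emph{(i)} The bounds \eqref{both} hold for $S_d$, $\Ham_d$ and the
polynomial Poisson algebra $\Poiss_{2n}$.

\emph{(ii)} Let $\g$ be $S_d$ or $\Ham_d$, let $w$ be large, and put
$Q=w^{d/(d+1)}$. All but a fraction $e^{-cQ}$ of the homology of weight
at most $w$ lies in degrees between $cQ$ and $CQ$.

\emph{(iii)} $\dim H^q(\Dif_n;\C)\le C^q$ for $q\ge1$.
\end{corollary}

\begin{proof}
(i) For $S_d$ and $\Ham_d$ combine Theorems 1.2 and 2.1. The algebra
$\Poiss_{2n}$ contains $\n\subset\Ham_{2n}$ with finite codimension, so
the argument for \eqref{HS} gives the upper bound. The Gysin sequence of
the central extension gives
$b_j(\Ham_{2n})\le b_j(\Poiss_{2n})+b_{j-2}(\Ham_{2n})$, and hence the
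lower bound.

(ii) By Theorem~1.2 this homology has dimension at least $e^{c_1Q}$. By
Theorem~2.1, for small $c$ the degrees below $cQ$ contribute at most
$e^{c_1Q/2}$. There are no chains of weight at most $w$ and degree above
$CQ$, since $\dim\g_m=O(m^{d-1})$.

(iii) Filter $\Dif_n$ by total degree in $x_i,\partial_i$, shifted
by~$2$. The associated graded Lie algebra is $\Poiss_{2n}$. On $q$-chains
the filtration is exhaustive and bounded below, so
$b_q(\Dif_n)\le b_q(\Poiss_{2n})$.
\end{proof}

\begin{remark}
The number of products of lifting cocycles of total degree at most $q$ is
$e^{O(\sqrt q)}$. By (i), their Hamiltonian limits span only an
exponentially small fraction of the cohomology of $\Poiss_{2n}$ in these
degrees.
\end{remark}

\section{Proof of the Key Lemma}

\subsection{}
For $a,b\in\B$ put
$$
\ell_a(x)=\frac{h_a}{D(x,a)},\qquad
K(a,b)=\frac{\sqrt{h_ah_b}}{D(a,b)}\le1 .
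$$
The triangle inequality gives $K(a,b)K(b,x)\le8K(a,x)$. Call a positive
function $g$ on $\B$ \emph{tempered} if $g(a)\le CK(a,b)^{-j}g(b)$ for
some $j$ depending only on~$d$. The functions $h$ and $D(\cdot,x)$,
$|x|\le1$, are tempered, uniformly in~$x$. So are positive constants, and
sums, products and fixed real powers of tempered functions. In particular
$u_{r,y}$ is tempered, uniformly in $r$ and~$y$.

\emph{The letter $N$ denotes an exponent which may decrease from line to
line, but which depends only on $k$ and $d$ and tends to infinity
with~$k$.} Only finitely many such exponents occur, and we choose $k$ so
that all of them are large enough.

By \cite[1.4.10]{R}, $\int h_a^jD(a,b)^{-j'}da\le Ch_b^{j-j'}$ for real
$j,j'$ with $d<j<j'$. Hence, for tempered $g$,
\begin{equation}\label{FR}
\int K(a,b)^Ng(a)\,da\le Cg(b),\qquad
\int h_a^{-\gamma}\ell_a(b)^Nda\le Ch_b^{-\gamma}.
\end{equation}

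All vector fields below have their homogeneous components in $\n$.

\begin{defin}
(i) We write $X=O_a(A)$ if $|JX(x)|\le CA\,K(a,x)^N$ on $\B$.

(ii) A field $X$ is a \emph{molecule at $a$} if it is holomorphic for
$|x|^2<1+h_a/2$ and satisfies there
$$
|\la X(x),x\ra|+h_a^\beta|X(x)|\le C\ell_a(x)^N .
$$
\end{defin}

On this larger ball we still have $D(x,a)\ge h_a/4$ and
$|x-a|^2\le2D(x,a)$.

\begin{lemma}
\emph{(i)} The field $h_a^\gamma\varphi_a$ is a molecule at $a$.

\emph{(ii)} If $X$ is holomorphic and $|X|\le Ah_a^{-\beta}\ell_a^N$ for
$|x|^2<1+h_a/4$, then $X=O_a(Ah_a^\gamma)$. In particular
$\varphi_a=O_a(1)$.

\emph{(iii)} Let $X,Y$ be molecules at $a,b$, where $h_a\ge h_b$. Then
$EY=O_b(h_b^{\gamma-1})$ and
$$
[X,Y]=\la X(b),b\ra\,EY+
O_b\bigl(h_b^\gamma(h_ah_b)^{-1/2}\ell_a(b)^N\bigr).
$$
\end{lemma}

\begin{proof}
(i) Put $\zeta=\la x,a\ra$. Then
$\varphi_{a,v}=c\,h_a^\kappa E^{-k}\Pi\bigl(v(1-\zeta)^{-2\kappa}\bigr)$,
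where $\Pi$ is the orthogonal projection to $\n$ in each degree. Dividing
the $m$-th Taylor coefficient of a function $f$ with $f(0)=0$ by $m+j$,
$j\ge0$, replaces $f$ by $\int_0^1t^{j-1}f(t\zeta)\,dt$. This turns a
bound $|1-\zeta|^{-j'}$ with $j'>1$ into $C|1-\zeta|^{1-j'}$. The terms
with $m<m_0$ are bounded. For $W_d$ we get
$|\varphi_a|\le Ch_a^\kappa|1-\zeta|^{k-2\kappa}$, as required.

In the other two cases, for $m\ge m_0$,
$$
\Pi(v\zeta^m)=\frac{j\,v\zeta^m+m\,\zeta^{m-1}Px}{m+j},
$$
where $P$ is a linear map with $\|P\|\le2$ and $\la Px,a\ra=0$. Indeed,
in each degree the scalar product is proportional to the one in which
$x_i$ is adjoint to $\partial_i$. For $S_d$ the orthogonal complement
consists of the fields $f(x)x$. This gives $j=d-1$ and
$Px=\zeta v-\la v,a\ra x$. For $\Ham_d$, with symplectic matrix $\Omega$,
we have $\Pi X=\Omega\nabla(x\cdot\Omega^{-1}X)/(m+1)$. This gives $j=1$
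and $Px=(x\cdot\Omega^{-1}v)\Omega\bar a$. Thus
$$
\varphi_a=h_a^\kappa\bigl(f_1(\zeta)v+f_0(\zeta)Px\bigr),\qquad
|f_i(\zeta)|\le C|1-\zeta|^{k+i-2\kappa}.
$$
Since $|\la Px,x\ra|=|\la Px,x-a\ra|\le C|1-\zeta|^{1/2}$, the claim
follows.

(ii) Apply Cauchy's estimate to $t\mapsto X(e^tx)$ on the disc
$|t|\le c(h_x+h_a)$, where $\ell_a$ changes by a bounded factor. We get
$$
|JX(x)|\le CA\,h_x^{\beta+\gamma}h_a^{-\beta}
\min(1,h_x/h_a)^k\,\ell_a(x)^N .
$$
Now use $\min(1,h_x/h_a)\,\ell_a(x)\le K(a,x)$ and the fact that $h$ is
tempered.

(iii) For a molecule $Y$ at $b$, a vector $v$ and $|x|^2<1+h_b/4$,
Cauchy's estimate on the line $x+\C v$ gives
\begin{equation}\label{cauchy}
|\partial_vY(x)|\le C\Bigl(\frac{|\la v,x\ra|}{h_b}+
\frac{|v|}{h_b^{1/2}}\Bigr)h_b^{-\beta}\ell_b(x)^N .
\end{equation}
Taking $v=x$ gives the bound for $EY$. Now put
$v=X(x)-\la X(b),b\ra x$. The remainder in (iii), evaluated at $x$, is
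$\partial_vY-\partial_YX$.

Let $D=D(x,b)$ and $A=\max(\ell_a(x),\ell_a(b))^N$. Clearly
$|v|\le CAh_a^{-1/2}$. We claim that
$$
|\la v,x\ra|\le CA\,(D/h_a)^{1/2}.
$$
This is obvious if $D\ge ch_a$. Otherwise note that
$|\la x-b,b\ra|\le CD$ and $|x-b|\le CD^{1/2}$. So the holomorphic
function $\la X(b+t(x-b)),b\ra$ is bounded by $CA$ for
$|t|\le c'(h_a/D)^{1/2}$, and Schwarz's lemma gives the required bound
for $\la X(x)-X(b),b\ra$. The remaining terms $\la X(x),x-b\ra$ and
$\la X(b),b\ra(1-|x|^2)$ satisfy it directly.

Apply \eqref{cauchy} to $\partial_vY$, and its analogue at $a$ to
$\partial_YX$. Both are at most
$CA(h_ah_b)^{-1/2}h_b^{-\beta}\ell_b(x)^N$. Finally,
$\ell_a(x)\le C\ell_a(b)/\ell_b(x)$ by the triangle inequality. (If
$|x|>1$, replace $x$ by $x/|x|$; this changes both distances by bounded
factors.) Lowering the exponent in $A$, we conclude by~(ii).
\end{proof}

\subsection{}
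For a bounded scalar or matrix function $f$ on $\B$, let $T_f=J^*fJ$ be
the Toeplitz operator on~$\cH$.

\begin{lemma}
\emph{(i)} If $X=O_a(1)$ and $|f|\le g$ with $g$ tempered, then
$T_fX=O_a(g(a))$.

\emph{(ii)} If $X=O_a(1)$, $Y=O_b(1)$ and $h_a\ge h_b$, then
$[X,Y]=O_b\bigl(h_a^{-\gamma}h_b^{-1}\ell_a(b)^N\bigr)$.
\end{lemma}

\begin{proof}
(i) Use $T_fX=\int f(x)JX(x)\varphi_x\,dx$, the bound
$\varphi_x=O_x(1)$, and \eqref{FR}.

(ii) Fix $x$ and put
$B(a,b)=h_a^{-\gamma}h_b^{-1}\ell_a(b)^NK(b,x)^N$. By Lemma~3.1, for all
$a',b'$,
$$
|J[\varphi_{a'},\varphi_{b'}](x)|\le C\bigl(B(a',b')+B(b',a')\bigr).
$$
Lower the exponent in $B$ until it is small compared with the exponents
in the bounds for $X$ and~$Y$. Integrating against $|JX(a')JY(b')|$, we
get $|J[X,Y](x)|\le C(B(a,b)+B(b,a))$. Since $h_a\ge h_b$, we have
$h_b^{-\gamma}h_a^{-1}\le h_a^{-\gamma}h_b^{-1}$ and
$\ell_b(a)\le K(a,b)\le\ell_a(b)$. So $B(b,a)$ is at most $CB(a,b)$ with
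the exponent halved.
\end{proof}

\subsection{Approximate automorphisms}
Fix $r,y,L$ and a number $0<\lambda\le1$. Until Subsection~3.6 constants
may depend on $L$, unless we say otherwise. They never depend on
$r,y,\lambda$. Put
$$
u=u_{r,y},\qquad u'=u_{r/L,y}\le u,\qquad
\xi=\lambda ru/h,\qquad\xi'=\lambda ru'/h .
$$
Then $\sum\xi(a_i)=\lambda M$ and $\sum\xi'(a_i)=\lambda M'$. We write
$\xi_b$ for $\xi(b)$, and similarly for other functions. Since
$D(x,y)\ge h_x/2$, the triangle inequality gives
\begin{equation}\label{uu}
u(x)\le Cu(b)\,\ell_x(b)^{-p}.
\end{equation}
Let $\tau$ be either of the functions $\lambda ru$ and
$\lambda r(u+u')$, and put
$$
f=(1-\tau/h)_+^\nu,\qquad s=T_f .
$$
The form $\la sX,X\ra$ is the analogue of $\|X\|^2$ for the smaller
domain $\{h>\tau\}$. For suitable ellipsoids the corresponding operator
preserves the bracket. We use this to show that $s$ nearly does.

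\begin{lemma}
For $h_a\ge h_b$, the field
$\Delta_{ab}=[s\varphi_a,s\varphi_b]-s[\varphi_a,\varphi_b]$ satisfies
$$
\Delta_{ab}=O_b\bigl(r^{-1}\xi_b(1+\xi_b)^{-3}h_a^{-\gamma}
\ell_a(b)^N\bigr).
$$
\end{lemma}

\begin{proof}
Write $D=D(x,b)$. We first find a Hermitian matrix
$\Theta\in\R+i\Lie G$ such that $\tau_b/2\le\Theta\le C\tau_b/r$, and
such that $\tau^0(x)=\la(e^\Theta-1)x,x\ra$ satisfies
\begin{equation}\label{fit}
|\tau(x)-\tau^0(x)|\le C\,\frac{\tau_b}r\,(D+\tau_b)\,\ell_x(b)^{-p}
\qquad(x\in\B).
\end{equation}
If $|b|<\frac12$, then $D\ge\frac12$, and $\Theta=\tau_b$ works by
\eqref{uu}. Let $|b|\ge\frac12$. There is a vector $v\perp b$ with
$|v|\le C\tau_br^{-1/2}$ and
\begin{equation}\label{taylor}
|\tau(x)-\tau_b-2\re\la x,v\ra|\le C\tau_br^{-1}D\,\ell_x(b)^{-p}.
\end{equation}
To see this, put $r_1=r+D(b,y)$ and suppose first that $D\le r$. The
function $\tau$ depends only on $\la x,y\ra$, and
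$$
|\la x-b,y\ra|\le|\la x-b,b\ra|+|x-b|\,|y-b|\le C(Dr_1)^{1/2}.
$$
On the segment from $\la b,y\ra$ to $\la x,y\ra$, its derivatives of
order $j\le2$ are at most $C\tau_br_1^{-j}$. So the second order Taylor
remainder is $O(\tau_bD/r_1)$. In the linear term split $y$ into a
multiple of $b$ and a vector orthogonal to $b$. The first part
contributes $O(\tau_bD/r_1)$. The second has length at most
$Cr_1^{1/2}$ and defines~$v$. If $D\ge r$, each term on the left of
\eqref{taylor} satisfies the bound separately, by \eqref{uu} and because
$\la x,v\ra=\la x-b,v\ra$.

Since $G$ is transitive on $\Sigma$, there is $\Xi\in i\Lie G$ with
$\Xi b=v$ and $\|\Xi\|\le C|v|$. Let $\Xi_0\in\R+i\Lie G$ be a
$G$-conjugate of $\mathrm{diag}(0,2,1,\dots,1)$ with kernel $\C b$. Put
$$
\Theta=\tau_b+\Xi+C_1\tau_br^{-1}\Xi_0 .
$$
As $\la\Xi b,b\ra=0$, we have $\Theta\ge\tau_b/2$ for large $C_1$. Also
$\|\Theta\|\le C\tau_b/r\le C$. Expanding at $b$, we get
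$$
\la\Theta x,x\ra=\tau_b+2\re\la x,v\ra+O(\tau_bD/r).
$$
The difference $\tau^0(x)-\la\Theta x,x\ra$ is at most
$$
C|\Theta x|^2\le C\bigl(|\Theta b|^2+\|\Theta\|^2D\bigr)
\le C\tau_br^{-1}(\tau_b+D).
$$
This proves \eqref{fit}.

The map $(UX)(x)=e^{\Theta/2}X(e^{-\Theta/2}x)$ is an automorphism
of~$\n$. It commutes with $E$, and it is self-adjoint because $G$ acts
unitarily. A linear change of variables in $\la UX,UY\ra$ shows that
$$
s_0:=U^2=T_{f_0},\qquad
f_0=(1-\tau^0/h)_+^\nu\,\det(e^\Theta)\,e^\Theta .
$$
We have $|f|,|f_0|\le C$, and by \eqref{fit}
$$
|f(x)-f_0(x)|\le C\tau_br^{-1}(1+\xi_b)\,\ell_x(b)^{-p-1}.
$$
If $f(x)\ne0$ then $\xi_x\le1$. If $f_0(x)\ne0$ then $h_x\ge c\tau_b$. In
either case $1+\xi_b\le CK(x,b)^{-j}$, with $j$ depending only on~$d$. So
each of the bounds for $f$, $f_0$ and $f-f_0$ may be multiplied by
$C(1+\xi_b)^{-4}K(x,b)^{-4j}$.

Since $s_0$ preserves the bracket,
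$$
\Delta_{ab}=[(s-s_0)\varphi_a,s\varphi_b]+[s_0\varphi_a,(s-s_0)\varphi_b]
-(s-s_0)[\varphi_a,\varphi_b].
$$
Apply Lemma~3.2 to each term, using the extra factor for the operator
which acts on $\varphi_b$ or on $[\varphi_a,\varphi_b]$. As
$\tau_b/h_b\le2\xi_b$, this gives the Lemma.
\end{proof}

\subsection{A peak vector field}
Put $o=(1-r/L)^{1/2}y$, so that $h_o=r/L$ and $\xi_o\le L$.

\begin{lemma}
There is a molecule $z$ at $o$ such that $\sigma(x)=\la z(x),x\ra$
satisfies
$$
\re\sigma\ge c\,u'-CL^{-1/4}u\quad\text{on }\B,
$$
where $c$ and $C$ do not depend on $L$.
\end{lemma}

\begin{proof}
Using $G$, assume that $y=(1,0,\dots,0)$. Put $t=(1-x_1)/r$, so that
$u=|1+t|^{-p}$ and $u'=|1+Lt|^{-p}$. Let
$$
F(x_1)=x_1^{m_0}(1+Lt)^{-1/4}(1+t)^{-k}.
$$
For $W_d$ take $z=F\partial_1$. In the other two cases take
$z=F\partial_1-x_2F'\partial_2$, which is divergence-free, and
Hamiltonian for even~$d$. For $|x|^2<1+h_o/2$ we have
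$\re Lt\ge-\frac14$ and $|x_2|^2\le Cr|1+t|$, and $\ell_o$ is comparable
to $|1+t|^{-1}$. So $z$ is a molecule at~$o$.

For the rest of the proof the constants do not depend on~$L$. On $\B$ we
have $\re t>0$ and $|x_2|^2\le2r|t|$. Therefore
$$
\frac{F'}F=\frac{m_0}{x_1}+\frac L{4r(1+Lt)}+\frac k{r(1+t)},\qquad
\frac{L|x_2|^2}{4r|1+Lt|}\le\frac12 .
$$
The function $\sigma$ is $F\bar x_1$ or $F\bar x_1-|x_2|^2F'$. Hence
there is $t_0>0$, independent of $L$ and $r$, such that for $|t|\le t_0$
$$
\sigma=(1+Lt)^{-1/4}(1+\varrho),\qquad|\varrho|\le\tfrac35 .
$$
Since $\frac\pi8+\arcsin\frac35<\frac\pi2$, in this region
$\re\sigma\ge c|1+Lt|^{-1/4}\ge cu'$. For $|t|\ge t_0$, both $|\sigma|$
and $u'$ are at most $CL^{-1/4}u$.
\end{proof}

Since $z$ is a molecule, we also have $|\sigma|\le Cu$ and
$z=O_o(r^\gamma)$.

\subsection{The homotopy formula}
Let $\omega$ be a harmonic $q$-chain of norm~$1$. For an operator $A$,
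let $\Gamma(A)$ be the induced map of exterior algebras. Let $\iota_X$ be
the adjoint of exterior multiplication by $X$, and write
$\iota_a=\iota_{\varphi_a}$. Put
$$
\|\psi\|_*^2=\la\Gamma(T_{(1+\xi)^{-2}})\psi,\psi\ra,\qquad
\rho(a)=\|\iota_a\omega\|_* .
$$
For a function $g\ge0$ put $\cE[g]=\int g\,(1+\xi)^{-2}\rho^2da$. By
\eqref{prob},
\begin{equation}\label{EE}
\cE[g]=\Ex\sum_ig(a_i)\prod_j(1+\xi(a_j))^{-2}
\le\Ex\frac{\sum_ig(a_i)}{(1+\lambda M)^2}.
\end{equation}
We use three inequalities, with constants independent of the degree of
the chains:
\begin{gather}
|\la\Gamma(s)\psi,\psi'\ra|\le\|\psi\|_*\|\psi'\|_*,\label{CS}\\
\|\iota_X\psi\|_*\le C(1+\xi_a)\|\psi\|_*\quad\text{if }X=O_a(1),
\label{pauli}\\
\iint g(b)K(b,x)^N\rho(b)\rho(x)\,db\,dx\le C\int g\rho^2db
\quad\text{for tempered }g.\label{schur}
\end{gather}
The first holds because $0\le f\le(1+\xi)^{-2}$. The third follows from
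\eqref{FR} and $2\rho(b)\rho(x)\le\rho(b)^2+\rho(x)^2$. For the second,
put $A=(1+\xi)^{-1}J$ and $Y=(1+\xi)JX\in L^2(\B,da;\C^d)$. Then
$\|\psi\|_*=\|\Gamma(A)\psi\|$ and $A^*Y=X$, so
$\Gamma(A)\iota_X=\iota_Y\Gamma(A)$. On an exterior algebra the operator
$\iota_Y$ has norm $\|Y\|$, and $\|Y\|\le C(1+\xi_a)$ by \eqref{FR}. This
is the step which needs antisymmetry.

For a function $g\ge0$ and a configuration put
$$
\pi_i(g)=(1-g(a_i))_+^{\nu-1}\prod_{j\ne i}(1-g(a_j))_+^\nu,\qquad
\delta_i=\pi_i(\xi)-\pi_i(\xi+\xi')\ge0 .
$$

\begin{lemma}
$\displaystyle
\Bigl|\Ex\sum_i\frac r{h_i}\,\sigma(a_i)\,\delta_i\Bigr|
\le C\,\cE\bigl[u(1+r/h)^{1/2}+\xi(1+r/h)^\gamma\bigr].$
\end{lemma}

\begin{proof}
Normalize the boundary by $\partial(X\wedge Y)=[X,Y]$. Let $\theta$ be
the action of $z$ on chains, so that
$\theta\psi=\partial(z\wedge\psi)+z\wedge\partial\psi$. We evaluate
$\la\theta\Gamma(s)\omega,\omega\ra$ in two ways. Infinite chains are
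treated weight by weight; only finitely many weights pair with $\omega$.
The integrals below converge absolutely by Lemma~3.2, since
$|JX|=O(h^\kappa)$ for a polynomial field~$X$.

\emph{First evaluation.} Since $\omega$ is harmonic,
\begin{align*}
\la\theta\Gamma(s)\omega,\omega\ra
&=\la(\partial\Gamma(s)-\Gamma(s)\partial)\omega,\iota_z\omega\ra\\
&=\iint_{h_a\ge h_b}\la\Delta_{ab}\wedge\Gamma(s)\iota_b\iota_a\omega,
\iota_z\omega\ra\,da\,db .
\end{align*}
By \eqref{CS}, the integrand is at most
$\int|J\Delta_{ab}(x)|\,\|\iota_a\iota_b\omega\|_*
\|\iota_z\iota_x\omega\|_*\,dx$. By \eqref{pauli} and \eqref{uu},
$$
\|\iota_a\iota_b\omega\|_*\le C(1+\xi_b)\ell_a(b)^{-p}\rho(b),\qquad
\|\iota_z\iota_x\omega\|_*\le Cr^\gamma\rho(x).
$$
Insert Lemma~3.3, integrate over $a$ by \eqref{FR}, and apply
\eqref{schur}. We obtain
\begin{equation}\label{first}
r\,|\la\theta\Gamma(s)\omega,\omega\ra|\le C\,\cE[\xi\,(r/h)^\gamma].
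\end{equation}

\emph{Second evaluation.} Since $\theta$ is a derivation of the exterior
algebra,
\begin{equation}\label{second}
r\la\theta\Gamma(s)\omega,\omega\ra=
r\int f(b)\,\la[z,\varphi_b]\wedge\Gamma(s)\iota_b\omega,\omega\ra\,db .
\end{equation}
Write $[z,\varphi_b]=\sigma(b)E\varphi_b+P_b+Q_b$, where $Q_b=0$ if
$h_b\le h_o$, and $Q_b=[z,\varphi_b]$ otherwise. By Lemmas 3.1(iii)
and~3.2(ii),
$$
rP_b=O_b\bigl(u(b)(r/h_b)^{1/2}\bigr),\qquad rQ_b=O_o(A_b),
$$
where $A_b=(r/h_b)^\gamma\ell_b(o)^N$ for $h_b>h_o$ and $A_b=0$
otherwise. Note that $A_b\le C$ and $\int A_b\,db\le C$. We treat the
three parts of \eqref{second} in turn.

(a) \emph{The main part.} We have $\iota_b\omega=h_b^\kappa F(b)$, where
$F$ is a holomorphic polynomial with values in $\Lambda^{q-1}\n$. Also
$\iota_{E\varphi_b}\omega=h_b^\kappa\sum b_j\,\partial F/\partial b_j$.
With $\bar E=\sum\bar b_j\,\partial/\partial\bar b_j$, the main part is
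$$
r\int\sigma\,(h-\tau)_+^\nu\,\bar E\la\Gamma(s)F,F\ra\,dV .
$$
Integrate by parts. We have $\bar E\sigma=\sigma$ and $\bar Eh=h-1$. Where
$h>\tau$, we have $|\bar E\tau|\le C\tau/r\le Ch/r$. So
$$
-(\bar E+d)\bigl(\sigma(h-\tau)_+^\nu\bigr)
=\sigma\,(h-\tau)_+^{\nu-1}\bigl(\nu+O(h/r)\bigr).
$$
Therefore the main part equals
$$
\nu\,\Ex\sum_i\frac r{h_i}\,\sigma(a_i)\,\pi_i(\tau/h)+O(\cE[u]).
$$

(b) \emph{The part with $P_b$} is at most $C\cE[u(r/h)^{1/2}]$, by
\eqref{CS}, \eqref{schur} and $f\le(1+\xi)^{-2}$.

(c) \emph{The part with $Q_b$.} Here we estimate only the difference
between the two choices of $\tau$. Denote the corresponding data by $f,s$
and $f',s'$. Put $\psi=\iota_b\omega$ and $\psi'=r\iota_{Q_b}\omega$. The
operator $f(b)\Gamma(s)-f'(b)\Gamma(s')$ on $\Lambda^{q-1}\cH$ is a
Toeplitz operator in $q-1$ variables $x_j$. By the mean value theorem,
its symbol lies between $0$ and
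$$
\nu\Bigl(\xi_b+\sum_j\xi(x_j)\Bigr)\prod_j(1+\xi(x_j))^{-2}.
$$
So the difference of the integrands is at most
$$
\nu\,\xi_b\|\psi\|_*\|\psi'\|_*+
\nu\int\xi_x(1+\xi_x)^{-2}\|\iota_x\psi\|_*\|\iota_x\psi'\|_*\,dx .
$$
Only points with $h_b>h_o$ matter, and for them $\xi_b\le Lu(b)\le L$. By
\eqref{pauli} we have $\|\iota_x\psi\|_*\le C\rho(x)$ and
$\|\iota_x\psi'\|_*\le CA_b\rho(x)$. Hence the second summand contributes
at most $C\cE[\xi]$. For the first, note that $u(1+\xi)^{-2}$ is tempered
and is comparable to $1$ at~$o$. By the Cauchy--Schwarz inequality,
$$
\|\psi'\|_*\le CA_b\int K(o,x)^N\rho(x)\,dx\le CA_b\,\cE[u]^{1/2},
\qquad
\int A_b\,\xi_b\,\rho(b)\,db\le C\,\cE[u]^{1/2}.
$$
So the first summand contributes at most $C\cE[u]$.

Subtract the two instances of \eqref{second} and compare with
\eqref{first}. This proves the Lemma.
\end{proof}

\subsection{}
\begin{proof}[Proof of Key Lemma]
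Now $c$ and $C$ are again independent of~$L$. Differentiating
$\pi_i(\xi+\vartheta\xi')$ in $\vartheta\in[0,1]$, we find
$$
\delta_i\le\nu\lambda M'e^{-\lambda M},\qquad\text{and}\qquad
\delta_i\ge2^{-\nu}\lambda M'\quad\text{if }\lambda M\le\tfrac14 .
$$
Hence $\int_0^1\delta_i\,\lambda^{-\eta}d\lambda$ lies between two
positive constant multiples of $M'(1+M)^{\eta-2}$. By Lemma~3.4,
$$
\int_0^1\sum_i\frac r{h_i}\re\sigma(a_i)\,\delta_i\,
\frac{d\lambda}{\lambda^\eta}
\ge\bigl(cM'-CL^{-1/4}M\bigr)M'(1+M)^{\eta-2}.
$$
On the other hand,
$$
\int_0^1\frac{\lambda^{-\eta}d\lambda}{(1+\lambda M)^2}\le C(1+M)^{\eta-1},
\qquad
\int_0^1\frac{\lambda^{1-\eta}d\lambda}{(1+\lambda M)^2}\le C(1+M)^{-1}.
$$
By \eqref{EE}, the integral of the right side of Lemma~3.5 against
$\lambda^{-\eta}d\lambda$ is therefore at most $C_L\Ex R_{r,y}$. This is
the inequality of the Key Lemma, and the proof of Theorem~2.1 is
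complete.
\end{proof}

By \eqref{both}, the number $\limsup b_q(\g)^{1/q}$ is finite and greater
than $1$ for $\g=\Ham_d$ and $\g=S_d$. We expect more.

\begin{conjecture}
For $\g=\Ham_d$ and $\g=S_d$ the limit
$\lim\limits_{q\to\infty}b_q(\g)^{1/q}$ exists.
\end{conjecture}

\end{document}
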